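\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\fr{\mathfrak r}\def\ft{\mathfrak t}
\def\fn{\mathfrak n}\def\fq{\mathfrak q}
\def\so{\mathfrak{so}}\def\gl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}
\def\cM{\mathcal M}\def\cC{\mathcal C}\def\cH{\mathcal H}
\def\der{\mathrm{der}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spin}{Spin}

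\begin{document}

\title[On the $p$-adic variational Hodge conjecture for K3 surfaces]{On the $p$-adic Variational Hodge Conjecture for Products of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic variational Hodge conjecture of Fontaine and Messing for arbitrary products of primitively polarized K3 surfaces over a finite extension of $W(\bar\F_p)$. That is, an algebraic class on the special fiber lifts to characteristic zero if and only if it lies in the expected step of the Hodge filtration. There is no restriction on $p$, the ramification, the codimension, the heights or the Picard ranks. The conjecture follows for Hilbert schemes and moduli spaces of stable sheaves on such surfaces.

Further, we show that numerical and crystalline homological equivalence agree on every product of K3 surfaces over $\bar\F_p$. Both results use the recent proof of the Hodge conjecture for products of complex K3 surfaces. Neither uses the algebraicity of the Kuga--Satake correspondence.
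\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many results on K3 surfaces in positive characteristic are proved by lifting a surface to characteristic zero together with a line bundle, an automorphism or a Fourier--Mukai kernel. A lift puts a Hodge filtration on crystalline cohomology, and the class of anything that lifts must respect this filtration. Fontaine and Messing conjectured that, with rational coefficients, this is the only obstruction (see \cite{Em}, \cite{BEK}).

\begin{conjecture}[Fontaine--Messing]\label{FM}
Let $X$ be smooth and projective over a complete discrete valuation ring of characteristic $0$, with fraction field $K$ and perfect residue field $k$ of characteristic $p$. Let $z\in CH^r(X_k)_\Q$. The crystalline class of $z$ is the class of an element of $CH^r(X)_\Q$ if and only if it lies in $\Fil^rH^{2r}_{DR}(X_K)$.
\end{conjecture}

Berthelot and Ogus \cite{BO} proved this for divisors in the early 1980's. In higher codimension, Bloch, Esnault and Kerz \cite{BEK} showed, in the unramified case and for large $p$, that such a class deforms formally; see \cite{AMMN} for the general case. What remains is to algebraize the formal class. The Hodge conjecture does not formally give this, because the class of $z$ has no evident reason to be rational in the singular cohomology of the generic fiber.

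For a product of two K3 surfaces, Lieblich and Olsson (\cite{LO}, Theorem 7.1) proved that the kernel of a derived equivalence lifts over the Witt vectors when it respects the Hodge filtrations. Srivastava \cite{Sr} used their work to study autoequivalences and Fourier--Mukai partners in positive characteristic, and showed that automorphisms of an ordinary K3 surface lift to its canonical lift. Yang \cite{Ya} studied the lifting of isogenies. All these results concern correspondences that act as isometries. In this article we treat all cycles on all products.

\begin{theorem}\label{main}
Let $R$ be the ring of integers of a finite extension of $W(\bar\F_p)[1/p]$. Let $X_1,\dots,X_n$ be K3 surfaces over $R$, not necessarily distinct, each carrying an ample line bundle that is primitive on the special fiber. Then Conjecture \ref{FM} holds for $X_1\times_R\dots\times_RX_n$ in every codimension.
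\end{theorem}

When the ramification index is less than $p-1$, every projective K3 surface over $R$ has such a line bundle, by a theorem of Raynaud (see \cite{EJ}). This includes $R=W(\bar\F_p)$ for odd $p$. On the way to Theorem \ref{main} we prove a case of the standard conjectures.

\begin{theorem}\label{D}
On every product of K3 surfaces over $\bar\F_p$, numerical equivalence coincides with homological equivalence for crystalline cohomology.
\end{theorem}

For the square of one K3 surface this follows from the work of Ito, Ito and Koshikawa \cite{IIK}, whose CM lifts we use throughout. Both theorems also rely on the Hodge conjecture for products of complex K3 surfaces, proved in the recent preprint \cite{OAI} and stated below as Theorem \ref{HC}. We do not treat residue fields transcendental over $\F_p$, nor lifts on which every polarization becomes divisible in the special fiber.

In Section \ref{prelim} we recall the results that we need. In Section \ref{secD} we prove Theorem \ref{D}. A Frobenius invariant line need not be of Hodge type on a CM lift, but a tensor power of it is of Hodge type on the product of the $p$-adic Galois conjugates of that lift. In Section \ref{secfil} we restate Theorem \ref{main} as the equality of two Lie algebras: the Hodge Lie algebra $\g$ of the generic fiber, and the subalgebra $\h$ that kills all classes satisfying the Fontaine--Messing condition. In Section \ref{secKS} we show that $\g$ and $\h$ have the same commutant on the cohomology of the Kuga--Satake varieties (Proposition \ref{commutant}). For this we construct a second family of lifts, with complex multiplication, on which $\h$ becomes rational. In Section \ref{secproof} we deduce $\h=\g$ and give applications to correspondences, canonical lifts and moduli spaces.

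Several ideas have precedents. Milne \cite{Mi} deduced statements over finite fields from the Hodge conjecture for CM abelian varieties. Clozel \cite{Cl} studied numerical equivalence through the eigenlines of a CM algebra. Ancona and Fratila \cite{AF} use Tannakian groups to compare the cycles on the two fibers. Choosing a CM lift by means of a maximal torus follows Kisin \cite{Ki} and \cite{IIK}. The Lie theory in Section \ref{secproof} is in the spirit of Zarhin \cite{Za} and Commelin \cite{Co}.

\subsection{Conventions and Notations}
We put $k=\bar\F_p$ and $K_0=W(k)[1/p]$. We fix an isomorphism of an algebraic closure of $K_0$ with $\C$, so that $\bar\Q_p\subset\C$. The letter $R$ denotes the ring of integers of a finite extension of $K_0$, which we enlarge when needed. This is harmless: a cycle on $X_\C$ whose class is defined over $K$ can be averaged over its Galois conjugates and then closed up in $X$.

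For $Y$ smooth and projective over $k$, we write $H^*(Y)=H^*_{crys}(Y/W(k))\otimes\C$. Motives are homological motives with rational coefficients. A motive and its realization are denoted by the same letter. An \emph{algebraic class} is a $\Q$-linear combination of cycle classes.

We write $\pi$ for the Frobenius endomorphism of a model over a finite field, and replace it by a power whenever convenient. Its characteristic polynomial on a motive has rational coefficients, and its eigenvalues satisfy the Weil bounds \cite{KM}. Their normalized valuations are the \emph{slopes}.

\section{Preliminaries on K3 Surfaces and Their Lifts}\label{prelim}

Let $X$ be smooth and projective over $R$. We identify $H^*_{DR}(X_\C)$ with $H^*(X_k)$ by \cite{BO}. This is compatible with specialization of cycles \cite{GM}. The resulting filtered isocrystals are \textbf{weakly admissible} \cite{Ts}: on each sub-isocrystal the sum of the Hodge degrees is at most the sum of the slopes, with equality on the whole space.

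\begin{theorem}[\cite{BO}, Theorems 3.8 and 3.15]\label{BOthm}
If the class of a line bundle on $X_k$ lies in $\Fil^1$, then a power of the line bundle lifts to $X$. If $A$ is an abelian scheme over $R$ and an endomorphism of $A_k$ preserves the Hodge filtration of $H^1$, then a nonzero multiple of it lifts to $A$.
\end{theorem}

Let $Y$ be a primitively polarized K3 surface over $k$. Inside the motive $H^2(Y)(1)$, let $P(Y)$ be the orthogonal complement of the polarization and $t(Y)$ that of $\NS(Y)$. If $Y$ is supersingular, then $t(Y)=0$ by the Tate conjecture \cite{MP}, \cite{KMP}. If $Y$ has finite height $h$, the nonzero slopes are $\pm1/h$, and the part of slope $1/h$ is a simple isocrystal of rank $h$.

A \textbf{lift} of $Y$ is a lift $X$ over some $R$, together with the polarization. We write $T(X)\subset P(Y)$ for the orthogonal complement of $\NS(X_\C)$. The Hodge degrees of $P(Y)$ are $1,0,-1$, and $\Fil^1$ is a line. If $Y$ has finite height, then
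\begin{equation}\label{slope}
\Fil^1\ \text{is not contained in the part of slope}\le0 .
\end{equation}
Indeed the slopes of that part add up to $-1$, so this follows from weak admissibility.

The \textbf{Hodge grading} of a Hodge structure is the operator acting by $a$ on the part of type $(a,b)$. In weight zero, the Lie algebra of the Hodge group is the smallest Lie algebra defined over $\Q$ that contains the Hodge grading. The Hodge group is connected and reductive.

\begin{theorem}[\cite{OAI}]\label{HC}
Every rational Hodge class on a finite product of complex projective K3 surfaces is algebraic.
\end{theorem}

\begin{theorem}[Zarhin \cite{Za}]\label{Zarhin}
The Hodge endomorphisms of $T=T(X)$ form a totally real or CM field $E$. Put $m=\dim_ET$. The Hodge group is the restriction of scalars of a special orthogonal group in the first case, and of a unitary group in the second. So over $\C$ its Lie algebra $\g$ has one of the forms
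\begin{enumerate}
\item $T=\bigoplus_\sigma U_\sigma$ and $\g=\bigoplus_\sigma\so(U_\sigma)$, with $\dim U_\sigma=m\ge3$;
\item $T=\bigoplus_\sigma(U_\sigma\oplus U_\sigma^*)$ and $\g=\bigoplus_\sigma\gl(U_\sigma)$, with $\dim U_\sigma=m\geq 1$.
\end{enumerate}
The sums over $\sigma$ are orthogonal, and the Hodge grading is nonzero for exactly one $\sigma$.
\end{theorem}

It follows that $\g^\der$ is zero or $\Q$-simple, with one exception. In case (1) with $m=4$ it may be a sum of two $\Q$-simple ideals, each containing one factor $\fsl_2$ of every $\so(U_\sigma)$. We call $X$ a \textbf{CM lift} if $\g$ is abelian, that is, if $m=1$.

\begin{theorem}[Kuga--Satake construction; \cite{MP}, \cite{KMP}, \cite{IIK}]\label{KS}
There are an abelian variety $A_Y$ over $k$ and a morphism of isocrystals $\kappa:P(Y)\to\End H^1(A_Y)$ with the following properties.
\begin{enumerate}
\item $\kappa(v)^2$ is the scalar $c\,(v,v)$, for a constant $c\in\Q^\times$. Thus $H^1(A_Y)$ is a Clifford module.
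\item A power of the Frobenius of $A_Y$ acts through $\C^\times\cdot\Spin(P(Y))$.
\item $\kappa$ maps the divisor classes in $P(Y)$ into $\End(A_Y)_\Q$.
\item Every lift $X$ of $Y$ determines a lift $A$ of $A_Y$ such that $\kappa$ is an absolute Hodge class for $X_\C$ and $A_\C$.
\end{enumerate}
\end{theorem}

Let $s:\so(P(Y))=\Lambda^2P(Y)\to\End H^1(A_Y)$ be the spin representation defined by $\kappa$.

\begin{lemma}\label{spin}
Let $X$ be a lift of $Y$, and let $\mu\in\so(P(Y))$ be a grading that splits the Hodge filtration. Then $s(\mu)+\frac12$ splits the Hodge filtration of $H^1(A)$. If $\mu$ is the Hodge grading, so is $s(\mu)+\frac12$.
\end{lemma}

\begin{proof}
Let $e$ and $f$ span the eigenlines of $\mu$ for $1$ and $-1$. In a Clifford module, $s(\mu)$ acts by $\frac12$ on the image of $\kappa(e)$ and by $-\frac12$ on the image of $\kappa(f)$. These images are complementary and have the same dimension. Since $\kappa$ is a morphism of Hodge structures, the first lies in $H^{1,0}$. If $\mu$ is the Hodge grading, the second lies in $H^{0,1}$.
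\end{proof}

\begin{theorem}[Ito--Ito--Koshikawa \cite{IIK}]\label{IIK}
Let $Y$ have finite height.
\begin{enumerate}
\item The Tate conjecture holds for $Y\times Y$. In particular, the $\pi$-invariants of $P(Y)^{\otimes2}$ are spanned by algebraic classes.
\item Let $\ft$ be a $\Q$-vector space, possibly zero, of commuting, semisimple, skew, algebraic endomorphisms of $t(Y)$. Then $Y$ has a CM lift such that every element of $\ft$ is the specialization of a Hodge endomorphism.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{IIK}, part (2) is stated for the maximal tori of a reductive $\Q$-group $I$, whose image in the orthogonal group of $t(Y)$ is a form of the centralizer of $\pi$. Since these tori lift, $I$ acts by algebraic correspondences. By (1) and a count of dimensions, the image of its Lie algebra consists of all skew algebraic endomorphisms. This gives the statement above. The choice of cohomology theory plays no role, since (1) and the semisimplicity of $\pi$ imply that homological and numerical equivalence agree on $Y\times Y$.
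\end{remark}

\begin{lemma}\label{CMlift}
Let $X$ be a CM lift of a surface $Y$ of finite height $h$. Let $E$ be its field of Hodge endomorphisms, and let $\rho:E\to\C$ describe the action on $\Fil^1$.
\begin{enumerate}
\item $T(X)=t(Y)$ and $\pi\in E$. Thus $t(Y)$ is the sum of eigenlines $L_\tau$, one for each embedding $\tau:E\to\C$.
\item The set $\Sigma$ of those $\tau$ for which $L_\tau$ has positive slope has $h$ elements. It is the orbit of $\rho$ under $\Gal(\bar\Q_p/\Q_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $E$ acts by algebraic correspondences, so it commutes with $\pi$. Hence $\pi$ acts on $T(X)$ by an element of $E\otimes\C$. The traces of $\pi a$ for $a\in E$ are rational, so $\pi\in E$. It is not a root of unity, because $T(X)\supset t(Y)$ has nonzero slopes. Therefore $T(X)$ contains no nonzero divisor class of $Y$, which proves (1).

The algebra $E\otimes\Q_p$ acts on the simple isocrystal of slope $1/h$ through one of its field factors $E_v$. Frobenius permutes the factors of $E_v\otimes_{\Q_p}K_0$ transitively, so all $\Q_p$-embeddings of $E_v$ occur. Thus $\Sigma$ is one orbit. It contains $\rho$ by \eqref{slope}.
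\end{proof}

We will need to move $\rho$ inside $\Sigma$. Let $d$ be an automorphism of $\C$ that restricts to the $a$-th power of Frobenius on $K_0$, for some $a\ge0$. Such automorphisms induce every element of every finite quotient of $\Gal(\bar\Q_p/\Q_p)$.

\begin{definition}[Conjugate lift]\label{conj}
With $X$ as in Lemma \ref{CMlift}, let $X^d$ and $A^d$ be the base changes of $X$ and $A$ along $d$. Their special fibers are $Y^{(p^a)}$ and $A_Y^{(p^a)}$. Let $F$ be the relative Frobenius. We identify $P(Y^{(p^a)})$ with $P(Y)$ by the algebraic isometry $p^{-a}F^*$, and $H^1(A_Y^{(p^a)})$ with $H^1(A_Y)$ by the isogeny $F$. With these identifications we call $X^d$ a \textbf{conjugate lift} of $Y$.
\end{definition}

Morphisms of isocrystals commute with Frobenius. So these identifications carry the conjugate action of $E$ to the given one, and the conjugate of $\kappa$ to $\kappa$. We obtain three properties.
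\begin{itemize}
\item The surface $X^d$ has complex multiplication by $E$, and its line $\Fil^1$ is $L_{d\rho}$.
\item The class $\kappa$, being absolute Hodge, is a Hodge class for $X^d$ and $A^d$.
\item Homomorphisms between such varieties $A^d$ specialize to rational homomorphisms between the varieties $A_Y$.
\end{itemize}

\section{Numerical Equivalence on Products of K3 Surfaces}\label{secD}

Let $Y_1,\dots,Y_n$ be K3 surfaces of finite height, not necessarily distinct. Choose CM lifts $X_i$, with fields $E_i$ and embeddings $\rho_i$. The algebra $E_1\otimes\dots\otimes E_n$ is a product of fields, and it acts on $t(Y_1)\otimes\dots\otimes t(Y_n)$. Each field factor $E$ cuts out a motive
\[
M=\bigoplus_{\tau:E\to\C}L_\tau,\qquad L_\tau=L_{\tau_1}\otimes\dots\otimes L_{\tau_n}.
\]
We call such a motive \textbf{elementary}, and allow $n=0$. The Frobenius of $M$ is an element of $E$. The intersection form pairs $L_\tau$ with $L_{\bar\tau}$, so it is nondegenerate on $M$.

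\begin{proposition}\label{power}
Suppose that all slopes of the elementary motive $M$ vanish. Then, for some $r\ge1$, the direct summand $M_r=\bigoplus_\tau L_\tau^{\otimes r}$ of $M^{\otimes r}$ is spanned by algebraic classes. A nonzero algebraic class in $M_r$ has a nonzero component in every line $L_\tau^{\otimes r}$.
\end{proposition}

\begin{proof}
Choose a finite Galois extension of $\Q_p$ containing all conjugates of the $E_i$. Let $d_1,\dots,d_r$ be automorphisms as in Definition \ref{conj} that represent its Galois group. For each $j$, the field $E$ cuts out a summand $N_j$ of $\bigotimes_iT(X_i^{d_j})$, which specializes to $M$. The Hodge degree of $L_\tau$ in $N_j$ is
\[
\#\{i:\tau_i=d_j\rho_i\}-\#\{i:\bar\tau_i=d_j\rho_i\}.
\]
By Lemma \ref{CMlift}, as $j$ varies, $d_j\rho_i$ runs $r/h_i$ times through the embeddings of slope $1/h_i$. So the sum of these degrees over $j$ is $r$ times the slope of $L_\tau$, which is zero.

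The factor of $E^{\otimes r}$ given by the multiplication map cuts out a summand $N$ of $N_1\otimes\dots\otimes N_r$, which specializes to $M_r$. We have just shown that $N$ is of type $(0,0)$. By Theorem \ref{HC} its rational classes are algebraic. Their specializations form a one-dimensional $E$-vector space $Z$ with $Z\otimes_\Q\C=M_r$.

The intersection form is rational and nondegenerate on $Z$. An algebraic class in $M_r$ pairs rationally with $Z$, so it lies in $Z$. If it is nonzero, it generates $Z$ over $E$, and so all its components are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The motive of a product of K3 surfaces is a sum of Tate twists of elementary motives, compatibly with Poincar\'e duality. So it suffices to show that a nonzero algebraic class $z=\sum z_\tau$ in an elementary motive $M$ pairs nontrivially with some algebraic class.

We may assume that $\pi z=z$. Then $\tau(\pi)=1$ for one $\tau$, so $\pi=1$ in $E$ and the slopes of $M$ vanish. The projection $\sum z_\tau^{\otimes r}$ of $z^{\otimes r}$ to $M_r$ is algebraic and nonzero. By Proposition \ref{power}, every $z_\tau$ is nonzero. Hence the algebraic classes $Ez$ span $M$, and one of them pairs nontrivially with $z$.
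\end{proof}

Let $\cM$ be the category of direct summands of finite sums of tensor products of the motives $H^2(Y)(1)$, where $Y$ runs through the K3 surfaces over $k$. By Theorem \ref{D} and Jannsen's theorem \cite{Ja}, it is a semisimple Tannakian category over $\Q$. Cohomology is a fiber functor over $\C$.

\begin{corollary}\label{finite}
If all slopes of an object of $\cM$ vanish, its Tannakian group is finite. Every nonzero summand of $t(Y)$ has a nonzero slope.
\end{corollary}

\begin{proof}
The eigenvalues of $\pi$ on an elementary motive $M$ are conjugate over $\Q$. So they all occur in every nonzero summand of $M$. This proves the second claim, and it reduces the first to elementary motives with vanishing slopes. The group of such a motive commutes with $E$, so it preserves the lines $L_\tau$. By Proposition \ref{power} it acts on them by $r$-th roots of unity.
\end{proof}

\section{Motives with a Hodge Filtration}\label{secfil}

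\begin{definition}[Filtered motive]
A \textbf{filtered motive} is an object of $\cM$ with a weakly admissible filtration on its realization. A morphism is a morphism in $\cM$ that preserves the filtrations. We write $\cC$ for this category. An object has \textbf{type zero} if its only Hodge degree is $0$.
\end{definition}

Weakly admissible filtered isocrystals form an abelian category that is stable under duals and tensor products \cite{To}. Hence $\cC$ is Tannakian over $\Q$, with the same fiber functor as $\cM$. By weak admissibility, the slopes of an object of type zero vanish.

\begin{lemma}\label{simple}
For every lift $X$ of a K3 surface $Y$, the object $T(X)$ of $\cC$ is simple.
\end{lemma}

\begin{proof}
Let $M\subset T(X)$ be a nonzero proper subobject. The determinant of $\pi$ on $M$ is rational of absolute value $1$. So the slopes of $M$ add up to zero, and hence so do its Hodge degrees. The degrees $1$ and $-1$ occur once each in $T(X)$. Thus $M$ or $T(X)/M$ has type zero.

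Since $T(X)$ is self-dual, it has in either case a nonzero subobject of type zero. By Corollary \ref{finite}, this subobject projects to zero in $t(Y)$. So it is spanned by divisor classes lying in $\Fil^0$. These lift by Theorem \ref{BOthm}, which contradicts the definition of $T(X)$.
\end{proof}

We now fix $X_1,\dots,X_n$ as in Theorem \ref{main}, with special fibers $Y_i$. Put $P_i=P(Y_i)$ and $T_i=T(X_i)$. Let $\cH$ be the Tannakian category of Hodge structures generated by the $T_i$, and let $G$ be its group over $\C$. By Theorem \ref{HC}, specialization gives a tensor functor $\cH\to\cC$.

Let $H$ be the group, over $\C$, of the Tannakian subcategory of $\cC$ generated by the $T_i$. By Lemma \ref{simple} this subcategory is semisimple and $H$ is reductive. We have $H\subset G$, and we denote the Lie algebras by
\[
\h\subset\g\subset\bigoplus_i\so(P_i).
\]
We use the following standard facts \cite{Sa}.
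\begin{itemize}
\item We have $\Hom_\cC(M,N)\otimes\C=\Hom_H(M,N)$ and $\Hom_\cH(M,N)\otimes\C=\Hom_\g(M,N)$. In particular, a morphism in $\cC$ between objects of $\cH$ comes from $\cH$ as soon as it commutes with $\g$.
\item The groups of a subfamily of the $X_i$ are the projections of $G$ and $H$.
\item There is a cocharacter of $H$ that splits the filtration on all objects. We call its derivative $\mu\in\h$. It is conjugate under $G$ to the Hodge grading.
\item The group $H$ is the stabilizer of finitely many algebraic tensors $z_a$ in $\Fil^0$. So a power of $\pi$ lies in $H$. Moreover $\h$ is an object of $\cC$, being the kernel of $\xi\mapsto(\xi z_a)_a$. Likewise $\g$ is an object of $\cH$.
\end{itemize}

The cohomology of $X_1\times\dots\times X_n$ is a sum of Tate twists of tensor products of the $T_i$. For such a tensor product $M$, the algebraic classes of the special fiber that satisfy the condition of Conjecture \ref{FM} form $\Hom_\cC(1,M)$. The classes that lift form $\Hom_\cH(1,M)$. So Theorem \ref{main} is a consequence of the following statement.

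\begin{theorem}\label{equal}
We have $\h=\g$. Equivalently, the functor $\cH\to\cC$ is fully faithful.
\end{theorem}

\begin{lemma}\label{ideal}
\begin{enumerate}
\item The Lie algebra $\h$ acts trivially on every object of type zero.
\item If $\h$ is an ideal of $\g$, then $\h=\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An object of type zero generates the same Tannakian category in $\cC$ as in $\cM$, since all filtrations are trivial and all slopes vanish. Its group is finite by Corollary \ref{finite}.

(2) Let $\mathfrak z$ be the center of $\g$. Then $\h=\h^\der\oplus(\h\cap\mathfrak z)$. The projector of $\g^\der$ onto $\h^\der$ along the centralizer of $\h^\der$ is a morphism in $\cC$ that commutes with $\g$. The same holds for any projector in $\cC$ of $\mathfrak z$ onto $\h\cap\mathfrak z$. So both come from $\cH$, and $\h$ is defined over $\Q$ in singular cohomology. As an ideal containing $\mu$, it contains the Hodge grading. Hence $\h=\g$.
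\end{proof}

\begin{corollary}\label{CMcase}
Theorem \ref{equal} holds if all the $X_i$ have complex multiplication.
\end{corollary}

\begin{proof}
In this case $\g$ is abelian, so $\h$ is an ideal.
\end{proof}

\section{Endomorphisms of the Kuga--Satake Varieties}\label{secKS}

Let $A_i$ be the Kuga--Satake abelian scheme of $X_i$. Put
\[
A=\prod_iA_i,\qquad V_i=H^1(A_i),\qquad V=\bigoplus_iV_i .
\]
Both $\g$ and $\h$ act on $V$ through the spin representations. Let $B\subset\End V$ be the $\Q$-algebra of rational endomorphisms of the special fiber $A_k$. The aim of this section is the following.

\begin{proposition}\label{commutant}
Every endomorphism of $V$ that commutes with $\h$ commutes with $\g$.
\end{proposition}

The difficulty is that $\h$ is defined by cycles on K3 surfaces, while $B$ is defined by cycles on abelian varieties. The next two lemmas compare these rational structures.

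\begin{lemma}\label{wedge}
For a K3 surface $Y$ over $k$, the map $s$ sends algebraic classes in $\Lambda^2P(Y)$ to $\End(A_Y)_\Q$.
\end{lemma}

\begin{proof}
For exterior products of divisor classes this is Theorem \ref{KS}(3), which settles the supersingular case. In finite height, $t(Y)$ contains no nonzero algebraic class. So it remains to treat the algebraic classes in $\Lambda^2t(Y)$. They form a $\Q$-form of the reductive Lie algebra $\so(t(Y))^\pi$, which is spanned by its semisimple elements. By Theorem \ref{IIK}, such an element $\xi$ is a Hodge class on some lift. Then $s(\xi)$ is a Hodge endomorphism of the corresponding lift of $A_Y$, and we specialize it.
\end{proof}

\begin{lemma}\label{special}
Suppose that all the $Y_i$ have finite height. Then there are conjugate lifts $X_i'$ of the $Y_i$ such that the Hodge grading $\mu'\in\bigoplus_i\so(P_i)$ of the family $(X_i')$ lies in $\h$.
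\end{lemma}

\begin{proof}
By Lemma \ref{CMlift}, $\pi$ is semisimple. After taking a power, it generates a Zariski dense subgroup of a torus in $H$. The slope grading $\nu$ is a rational cocharacter of this torus. So $\h^\pi$ is reductive, has the same rank as $\h$, and contains $\nu$ in its center.

The motive $\h$ is a direct summand of $\bigoplus_i\Lambda^2P_i$. By Theorem \ref{IIK}(1), its algebraic classes are a $\Q$-form of $\h^\pi$. Let $\ft$ be a Cartan subalgebra of this $\Q$-form. Then $\ft_\C$ is a Cartan subalgebra of $\h$ containing $\nu$. Choose a system of positive roots for which $\nu$ is dominant. Choose $g\in H^0$ such that $\mu'=g\mu g^{-1}$ lies in $\ft_\C$ and is dominant.

Let $\ell_i=g\Fil^1P_i$ be the eigenline of $\mu'$ in $P_i$ for the eigenvalue $1$. It is killed by the positive root vectors. So every slope in the $\h$-module generated by $\ell_i$ is at most the slope of $\ell_i$. This module contains $\Fil^1P_i$. By \eqref{slope}, the slope of $\ell_i$ is positive. In particular $\ell_i\subset t(Y_i)$.

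The elements of $\ft$ commute with $\pi$, so they preserve $t(Y_i)$. By Theorem \ref{IIK}(2), there is a CM lift of $Y_i$ whose field $E_i$ contains their restrictions to $t(Y_i)$. Then $\mu'$ acts on $t(Y_i)$ by an element of $E_i\otimes\C$. Hence $\ell_i=L_{\tau_i}$ for some embedding $\tau_i$ of positive slope. On $P_i$ the operator $\mu'$ is therefore $1$ on $L_{\tau_i}$, $-1$ on $L_{\bar\tau_i}$, and $0$ on the orthogonal complement of these lines. By Lemma \ref{CMlift}(2), some conjugate $X_i'$ of our CM lift has $\Fil^1=L_{\tau_i}$. Its Hodge grading is the $i$-th component of $\mu'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{commutant}]
We divide the proof into four steps.

\emph{Step 1: $\End_\h(V)\subset B\otimes\C$.} By Theorem \ref{KS}(2), the Frobenius of $A_k$ over a large field $\F_q$ has the form $(c_ig_i)_i$, with $c_i\in\C^\times$ and $g_i\in\Spin(P_i)$. Comparing determinants shows that $c_i/\sqrt q$ is a root of unity. The image of $(g_i)$ in $\prod_i SO(P_i)$ is $\pi$. So a power of the Frobenius of $A_k$ is a scalar times an element of the connected group with Lie algebra $s(\h)$. The claim follows from Tate's theorem \cite{Ta}.

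\emph{Step 2: the factors of finite height.} Let $V_f$ be the sum of the $V_i$ for which $Y_i$ has finite height, and let $\h_f$ be the projection of $\h$ to these factors. Let $\fn$ be the kernel of the projection of $\h$ to the supersingular factors. It is an ideal of $\h_f$.

Apply Lemma \ref{special} to the factors of finite height. We get conjugate lifts $X_i'$, with Hodge grading $\mu'\in\h_f$. Let $A'$ be the product of their Kuga--Satake varieties.

Both $\h_f$ and $\fn$ are subobjects in $\cC$ of the sum of the corresponding $\so(P_i)$. Choose projectors in $\cC$ onto them. These are algebraic and commute with $\h_f$, hence with $\mu'$. So they also preserve the Hodge filtration defined by the $X_i'$. By Corollary \ref{CMcase}, they are Hodge classes for the $X_i'$.

Consequently $s(\h_f)$ and $s(\fn)$ are defined over $\Q$ in the singular cohomology of $A'$. The commutant of $\h_f$ in $\End V_f$ is thus spanned by rational endomorphisms. These commute with $s(\mu')$, so by Lemma \ref{spin} they come from $\End(A')_\Q$. After specializing, we see that $\End_\h(V_f)$ is spanned by elements of $B$. In the same way, the projector $\epsilon$ of $V$ onto $\fn V=\fn V_f$ along $V^\fn$ lies in $B$.

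\emph{Step 3: $\End_\h(V)$ is spanned by elements of $B$.} We have
\[
\End_\h(V)=\End_\h(\fn V)\oplus\End_\h(V^\fn).
\]
The first summand is $\epsilon\End_\h(V_f)\epsilon$, and Step 2 applies to it.

For the second, write $\h=\fn\oplus\fq$ in $\cC$. The motive $\fq$ embeds in the sum of the $\so(P_i)$ with $Y_i$ supersingular, so it is spanned by algebraic classes. By Lemma \ref{wedge}, $s(\fq)$ is spanned by elements of $B$. By Step 1, $\End_\h(V^\fn)$ is the commutant of $s(\fq)$ in $(1-\epsilon)B(1-\epsilon)\otimes\C$. This commutant is defined by linear equations over $\Q$, so it is spanned by elements of $B$.

\emph{Step 4: conclusion.} Let $b\in B$ commute with $\h$. It commutes with $s(\mu)$, so by Lemma \ref{spin} it preserves the Hodge filtration of $A$. By Theorem \ref{BOthm} it lies in $\End(A)_\Q$. The subalgebra $\{\xi\in\g:[s(\xi),b]=0\}$ is then defined over $\Q$, and by Lemma \ref{spin} it contains the Hodge grading. So it is all of $\g$.
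\end{proof}

\section{Lifting Algebraic Classes}\label{secproof}

We first treat the powers of one surface.

\begin{proposition}\label{one}
Theorem \ref{equal} holds for $n=1$.
\end{proposition}

\begin{proof}
Write $P=P_1$. Clifford multiplication gives nonzero $\so(P)$-equivariant maps $\Lambda^mP\to\End V$. They are injective, because $P$ has odd dimension and so $\Lambda^mP$ is irreducible. By Proposition \ref{commutant},
\begin{equation}\label{inv}
(\Lambda^mP)^\h=(\Lambda^mP)^\g\qquad\text{for all }m.
\end{equation}

Let $e$ and $f$ span the eigenlines of $\mu$ for $1$ and $-1$. Let $U$ and $U'$ be the $\h$-modules that they generate. Both are irreducible, since $P$ is semisimple and these eigenvalues are simple. We claim that $U$ is stable under $\g$.

If $U$ is nondegenerate, then its top exterior power is $\h$-invariant, and the claim follows from \eqref{inv}. Otherwise $U$ is totally isotropic. Then $U'$ is dual to $U$. It is also totally isotropic, as otherwise it would contain $e$. The operator equal to $1$ on $U$, to $-1$ on $U'$ and to $0$ on $(U\oplus U')^\perp$ is an $\h$-invariant element of $\Lambda^2P$. The claim again follows from \eqref{inv}.

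We use superscripts for the eigenspaces of $\mu$. The Lie algebra $\so(P)$ has degrees $-1,0,1$, and the map $\xi\mapsto\xi e$ is injective on $\so(P)^{-1}$. The line $\C e$ is stable under $\h^0\oplus\h^1$, so $U^0=\h^{-1}e$. Since $\g^{-1}e\subset U^0$, we get $\g^{-1}=\h^{-1}$. As both algebras are reductive, also $\g^1=\h^1$.

Thus the object $\g/\h$ has type zero. By Lemma \ref{ideal}(1) we have $[\h,\g]\subset\h$, and by Lemma \ref{ideal}(2) we have $\h=\g$.
\end{proof}

We return to arbitrary $n$. Let $\g_i$ be the Hodge Lie algebra of $T_i$. By Proposition \ref{one}, $\h$ maps onto $\g_i$, and the subobjects of $\g_i$ in $\cC$ are its Hodge substructures.

Write $\h^\der$ as a sum of ideals that are minimal among its nonzero subobjects in $\cC$. We call these the \textbf{components} of $\h$. A component maps to $\g_i$ either by zero or isomorphically onto a $\Q$-simple ideal. It remains to show that, when one component is shared by two surfaces, the same happens in $\g$.

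\begin{lemma}\label{link}
Let $\fr$ be a component of $\h$ with nonzero images $\fr_i\subset\g_i$ and $\fr_j\subset\g_j$. Then $V_i$ and $V_j$ contain a common irreducible $\h$-module $Q$, on which $\fr$ acts nontrivially and all other components act trivially.
\end{lemma}

\begin{proof}
Up to multiplicities, $V_i$ is the tensor product of the full spin modules of the summands indexed by $\sigma$ in Theorem \ref{Zarhin}. Let $\fr'$ be the sum of the complex simple factors of $\fr$ that do not commute with $\mu$. It is nonzero by Theorem \ref{Zarhin}.

\emph{Case 1: $\fr'\cong\fsl_2$.} There are three possibilities for $\g_i$.
\begin{itemize}
\item It is a sum of copies of $\so_3$, and $\fr_i=\g_i$. The spin module of each summand is the standard module of $\fsl_2$.
\item It is a sum of copies of $\so_4$, and $\fr_i$ contains one factor $\fsl_2$ from each. The spin module of each summand contains the standard module of this factor, on which the other factor acts trivially.
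\item It is a sum of copies of $\gl_2$, and $\fr_i=\g_i^\der$. The spin module of $U_\sigma\oplus U_\sigma^*$ is $\Lambda^\bullet U_\sigma\otimes\det^{-1/2}$. It contains the standard module of $\fsl_2$, with trivial action of the center.
\end{itemize}
Let $Q$ be the tensor product of the standard modules of all simple factors of $\fr$, with the centralizer of $\fr$ in $\h$ acting trivially. In all three cases $Q$ occurs in $V_i$. For the same reason it occurs in $V_j$.

\emph{Case 2: $\fr'\not\cong\fsl_2$.} Then $\fr_i=\g_i^\der$. Let $U_i\subset T_i$ be the irreducible submodule that contains $\Fil^1$. The image of $\fr'$ is $\so(U_i)$ with $\dim U_i\ge4$, or $\fsl(U_i)$ with $\dim U_i\ge3$. The same holds for $j$.

Choose a Borel subalgebra of $\fr'$ for which $\mu$ is dominant. In every case, $\Fil^1$ is the highest weight line of $U_i$. Its weight is the sum of the fundamental weights belonging to the simple roots of $\mu$-degree $1$. This description does not depend on $i$, so $U_i\cong U_j$ as $\fr$-modules. Such an isomorphism commutes with $\mu$, because $\mu$ acts by $1$ on both highest weight lines.

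In the linear case $U_i^*$ is not isomorphic to $U_i$, and the isomorphisms $U_i^*\cong U_j^*$ also commute with $\mu$. On all remaining summands of $T_i$ and $T_j$, both $\fr'$ and $\mu$ act trivially. Hence
\[
L=\Hom_\fr(T_i,T_j)
\]
is a nonzero object of $\cC$ of type zero. By Lemma \ref{ideal}(1), its elements commute with all of $\h$.

By Lemma \ref{simple}, the evaluation map $L\otimes T_i\to T_j$ is surjective. So every irreducible $\h$-constituent of $T_j$ occurs in $T_i$, and conversely by symmetry. Both modules are multiplicity free by Theorem \ref{Zarhin}, so they are isomorphic. After rescaling on the constituents, the isomorphism is an isometry. Hence $V_i$ and $V_j$ have the same irreducible $\h$-constituents. We take for $Q$ one on which $\fr$ acts nontrivially. The other components map to zero in $\g_i$, so they act trivially on $Q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{equal} and \ref{main}]
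Consider the set of pairs consisting of an index $i$ and a $\Q$-simple ideal of $\g_i^\der$. Above each pair lies exactly one component of $\h$, and exactly one $\Q$-simple ideal of $\g^\der$. This gives two equivalence relations on the set of pairs. The dimension of $\h^\der$ is the sum of the dimensions of representatives for the first relation. The dimension of $\g^\der$ is the corresponding sum for the second.

Suppose that $\fr_i$ and $\fr_j$ lie below the same component $\fr$. By Lemma \ref{link}, there is an $\h$-equivariant map $V_i\to V_j$ carrying a copy $Q_i$ of $Q$ isomorphically onto a copy $Q_j$. By Proposition \ref{commutant} this map is $\g$-equivariant. Moreover $Q_i$ and $Q_j$ are stable under $\g$, since $\h$ maps onto $\g_i$ and $\g_j$.

The $\Q$-simple ideal of $\g$ above $\fr_i$ acts nontrivially on $Q_i$, hence on $Q_j$. But $\fr_j$ is the only $\Q$-simple ideal of $\g_j^\der$ that acts nontrivially on $Q_j$. So $\fr_i$ and $\fr_j$ lie below the same ideal of $\g$.

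It follows that $\dim\g^\der\le\dim\h^\der$. Thus $\h$ contains $\g^\der$ and is an ideal of $\g$. By Lemma \ref{ideal}(2), $\h=\g$.
\end{proof}

\subsection{Correspondences, Canonical Lifts and Moduli Spaces}

The first consequence extends the cohomological content of the criterion of Lieblich and Olsson to arbitrary kernels and to ramified lifts.

\begin{corollary}
Let $X$ and $X'$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Morphisms of Hodge structures $H^2(X_\C,\Q)\to H^2(X'_\C,\Q)$ correspond bijectively to the maps $H^2(X_k)\to H^2(X'_k)$ that are algebraic and preserve the Hodge filtrations.
\item Let $\mathcal E\in D^b(X_k\times X'_k)$. Suppose that the induced map
\[
\textstyle\bigoplus_rH^{2r}(X_k)(r)\longrightarrow\bigoplus_rH^{2r}(X'_k)(r)
\]
preserves the Hodge filtrations. Then a positive multiple of $ch(\mathcal E)$ is the Chern character of a perfect complex on $X\times_RX'$.
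\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is a case of Theorem \ref{equal}. In (2), every component of the Mukai vector of $\mathcal E$ satisfies the condition of Conjecture \ref{FM}. The Todd class lifts, so the same holds for $ch(\mathcal E)$. By Theorem \ref{main}, $ch(\mathcal E)$ is the class of a rational cycle on the generic fiber. A multiple of it is thus the Chern character of a bounded complex of coherent sheaves there. This complex extends to the regular scheme $X\times_RX'$.
\end{proof}

The next consequence is the analogue, for all cycle classes, of the lifting of automorphisms in \cite{Sr}.

\begin{corollary}
Every algebraic class on a product of ordinary K3 surfaces over $\bar\F_p$ lifts to the product of their canonical lifts.
\end{corollary}

\begin{proof}
All line bundles extend to the canonical lift, and its Hodge filtration is split by the slope grading \cite{Ny}, \cite{DI}. A cycle class of codimension $r$ has slope $r$, so it lies in $\Fil^r$. Now apply Theorem \ref{main}.
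\end{proof}

\begin{corollary}
Let $Z$ be smooth and projective over $R$. Suppose that the motive of $Z_\C$ is a direct summand of a sum of Tate twists of motives of products of the surfaces $X_{i,\C}$, with the $X_i$ as in Theorem \ref{main}. Then Conjecture \ref{FM} holds for $Z$.

In particular, it holds when $Z_\C$ is a product of Hilbert schemes of points and of smooth projective moduli spaces of stable sheaves on the $X_{i,\C}$.
\end{corollary}

\begin{proof}
Let $a$ and $b$ be the correspondences that give the inclusion and the projection, so that $ba=\mathrm{id}$. Their specializations preserve algebraic classes and Hodge filtrations. If $z$ satisfies the condition of Conjecture \ref{FM}, then so does $a(z)$, which lifts by Theorem \ref{main}. Applying $b$ gives a lift of $z$. The hypothesis holds for Hilbert schemes by \cite{dCM} and for moduli spaces by \cite{Bu}.
\end{proof}

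\begin{thebibliography}{99}
\bibitem{AF} Ancona G., Fratila D., {\it Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods}, arXiv:2207.09213.
\bibitem{AMMN} Antieau B., Mathew A., Morrow M., Nikolaus T., {\it On the Beilinson fiber square}, Duke Math. J. 171, 2022.
\bibitem{BO} Berthelot P., Ogus A., {\it F-isocrystals and de Rham cohomology. I}, Invent. Math. 72, 1983.
\bibitem{BEK} Bloch S., Esnault H., Kerz M., {\it $p$-adic deformation of algebraic cycle classes}, Invent. Math. 195, 2014.
\bibitem{Bu} B\"ulles T.-H., {\it Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161, 2020.
\bibitem{dCM} de Cataldo M., Migliorini L., {\it The Chow groups and the motive of the Hilbert scheme of points on a surface}, J. Algebra 251, 2002.
\bibitem{Cl} Clozel L., {\it Equivalence num\'erique et \'equivalence cohomologique pour les vari\'et\'es ab\'eliennes sur les corps finis}, Ann. of Math. 150, 1999.
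\bibitem{Co} Commelin J., {\it The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. 6, 2019.
\bibitem{DI} Deligne P., Illusie L., {\it Cristaux ordinaires et coordonn\'ees canoniques}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.
\bibitem{EJ} Elsenhans A.-S., Jahnel J., {\it The Picard group of a K3 surface and its reduction modulo $p$}, Algebra Number Theory 5, 2011.
\bibitem{Em} Emerton M., {\it A $p$-adic variational Hodge conjecture and modular forms with complex multiplication}, preprint.
\bibitem{GM} Gillet H., Messing W., {\it Cycle classes and Riemann--Roch for crystalline cohomology}, Duke Math. J. 55, 1987.
\bibitem{IIK} Ito K., Ito T., Koshikawa T., {\it CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9, 2021.
\bibitem{Ja} Jannsen U., {\it Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107, 1992.
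\bibitem{KM} Katz N., Messing W., {\it Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23, 1974.
\bibitem{KMP} Kim W., Madapusi Pera K., {\it 2-adic integral canonical models}, Forum Math. Sigma 4, 2016; erratum to the appendix, ibid. 8, 2020.
\bibitem{Ki} Kisin M., {\it Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30, 2017.
\bibitem{LO} Lieblich M., Olsson M., {\it Fourier--Mukai partners of K3 surfaces in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 48, 2015.
\bibitem{MP} Madapusi Pera K., {\it The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201, 2015.
\bibitem{Mi} Milne J. S., {\it Lefschetz motives and the Tate conjecture}, Compositio Math. 117, 1999.
\bibitem{Ny} Nygaard N., {\it The Tate conjecture for ordinary K3 surfaces over finite fields}, Invent. Math. 74, 1983.
\bibitem{OAI} OpenAI, {\it The rational Hodge conjecture for products of K3 surfaces}, preprint, \url{https://github.com/openai/math}, October 2026.
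\bibitem{Sa} Saavedra Rivano N., {\it Cat\'egories Tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.
\bibitem{Sr} Srivastava T. K., {\it On derived equivalences of K3 surfaces in positive characteristic}, arXiv:1809.08970.
\bibitem{Ta} Tate J., {\it Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2, 1966.
\bibitem{To} Totaro B., {\it Tensor products in $p$-adic Hodge theory}, Duke Math. J. 83, 1996.
\bibitem{Ts} Tsuji T., {\it $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137, 1999.
\bibitem{Ya} Yang Z., {\it Isogenies between K3 surfaces over $\bar\F_p$}, Int. Math. Res. Not., 2022.
\bibitem{Za} Zarhin Yu. G., {\it Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341, 1983.
\end{thebibliography}

\end{document}
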